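\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathsf A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cj}{\mathfrak c}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\Cyl}{\operatorname{Cyl}}

\begin{document}
\title[Uniformity in arbitrary directions]{Uniformity in Arbitrary Directions and M\"obius Disjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an inverse theorem for bounded multiplicative functions on the boxes $y+a_1h_1+\dots+a_kh_k$, where $y\le X$ and $0\le a_i<X^\theta$. It is uniform in the directions $h_i\le X^{1-\theta}$. Together with the recent zero-free half-plane for Dirichlet $L$-functions, it shows that the M\"obius and Liouville functions are uniform on almost all such boxes. For $h_1=\dots=h_k=1$ this uniformity is a theorem of Matom\"aki, Radziwi\l\l, Tao, Ter\"av\"ainen and Ziegler. We deduce Chowla's conjecture for almost all dilates of an arbitrary pattern, Chowla's conjecture for split binary forms with coefficients up to $N^{1-\theta}$, and M\"obius disjointness from products of arbitrary periodic sequences with periods up to $X^{1-\theta}$.
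\end{abstract}
\maketitle

\section{Introduction}

Let $\bm\mu$ and $\bm\lambda$ be the M\"obius and Liouville functions, extended to even functions on $\Z$ that vanish at $0$. A sequence is \emph{deterministic} if it is obtained by evaluating a continuous function along an orbit of a topological dynamical system of zero entropy. The following conjecture is from \cite{Sar}.

\medskip
\noindent{\bf Sarnak conjecture.} \emph{If $\xi$ is deterministic, then $\sum_{n\le X}\bm\mu(n)\xi(n)=o(X)$.}
\medskip

Its logarithmic form asks for $\sum_{n\le X}\bm\mu(n)\xi(n)/n=o(\log X)$. Frantzikinakis and Host \cite{FH2} proved this form for systems with countably many ergodic measures. Huang, Tan and Xu \cite{HTX} extended it to systems with almost countable spectrum. Without such restrictions the problem is arithmetic. Tao \cite{Tao} showed that it is equivalent to the logarithmic Chowla conjecture, and also to a logarithmically averaged Gowers uniformity of $\bm\lambda$ on short intervals. This paper concerns the last property.

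Write $[H]=\{0,1,\dots,H-1\}$. A \emph{cylinder function} of $k$ variables is a product $u=u_1\cdots u_k$, where $|u_i|\le1$ and $u_i$ does not depend on the $i$-th variable. For $f:\N\to\mathbb C$ and $h=(h_1,\dots,h_k)\in\N^k$ put
\[
U(f;X,H,h)=\frac1X\sum_{1\le y\le X}\ \max_u\Bigl|\frac1{H^k}\sum_{a\in[H]^k}f(y+a\cdot h)\,u(a)\Bigr|.
\]
The maximum is over cylinder functions and is taken separately for each $y$. When $h=(1,\dots,1)$, this measures the Gowers $U^k$-norm of $f$ on intervals of length about $H$.

For $h=(1,\dots,1)$ much is known about $U(\bm\lambda;X,H,h)$. When $H\asymp X$ it tends to zero by the work of Green, Tao and Ziegler \cite{GT2,GTZ}; see \cite{FH1} for general multiplicative functions. Matom\"aki and Radziwi\l\l\ \cite{MR} treated $k=1$ and any $H\to\infty$. For $k=2$, the range $H\ge X^\theta$ is due to Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT2}, and shorter intervals were reached in \cite{MRTTZ,Wal,Pil}. For general $k$, the range $H\ge X^\theta$ is the main theorem of Matom\"aki, Radziwi\l\l, Tao, Ter\"av\"ainen and Ziegler \cite{MRTTZ}.

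Less is known when the directions grow with $X$. Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} treated $k=1$. Shao \cite{Shao} treated equal directions, on average over moduli up to $X^{1/2-\varepsilon}$. Unequal directions bring a new difficulty. For example, a product of two arbitrary sequences of periods $h_1$ and $h_2$ is a cylinder function on every box. The obstructions are therefore no longer nilsequences, and they can have large entropy.

Our main theorem allows all directions.

\begin{thm}\label{thm-A}
Let $k\ge2$ and $0<\theta,\delta<1$. There is $C=C(k,\theta,\delta)$ with the following property. Let $f$ be multiplicative with $|f|\le1$, and suppose that
\[
X\ge C,\qquad H\ge X^\theta,\qquad 1\le h_1,\dots,h_k\le X/H,\qquad U(f;X,H,h)\ge\delta.
\]
Then there are a Dirichlet character $\chi$ of modulus $q\le X^C$, a real number $t$ with $|t|\le X^C$, and $M\in[X^{1/2},X]$ such that
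\begin{equation}\label{eq-concl}
\Bigl|\sum_{n\le M}f(n)\chi(n)n^{-it}\Bigr|\ge\frac1C\,\frac{\varphi(q)}q\,M.
\end{equation}
\end{thm}

Moduli of polynomial size must be allowed: consider $f=\chi_1\cdots\chi_k$ with $\chi_i$ a character modulo a large prime $h_i$. For bounded directions, \cite{MRTTZ} gives better bounds on $q$ and $t$.

Theorem \ref{thm-A} uses no information on zeros of $L$-functions. To exclude \eqref{eq-concl} for $\bm\mu$ and $\bm\lambda$ we use the theorem of the recent preprint \cite{OAI}: no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. Any fixed zero-free half-plane would suffice. The next theorem and its three corollaries depend on this input.

\begin{thm}\label{thm-B}
Let $k\ge2$, $0<\theta<1$ and $f\in\{\bm\mu,\bm\lambda\}$. Then $U(f;X,H,h)\to0$ as $X\to\infty$, uniformly for $H\ge X^\theta$ and $1\le h_1,\dots,h_k\le X/H$.
\end{thm}

We give three applications. In each of them $k\ge1$ and $0<\theta<1$ are fixed, and the error term is uniform in all other data.

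The first is Chowla's conjecture for almost all dilates of a pattern, however spread out the pattern is. For a fixed pattern this is proved in \cite{MRTTZ}. The averaged Chowla theorem of \cite{MRT1} lets the shifts vary independently, whereas here only the common factor $d$ varies.

\begin{cor}\label{cor-dilates}
Let $D\ge X^\theta$, and let $1\le h_1<\dots<h_k\le X/D$ be integers. Then
\[
\sum_{d\le D}\Bigl|\sum_{n\le X}\bm\lambda(n)\bm\lambda(n+dh_1)\cdots\bm\lambda(n+dh_k)\Bigr|=o(DX).
\]
\end{cor}

The second concerns binary forms that split into linear factors. For fixed coefficients it follows from \cite{GT1,GT2,GTZ}. Coefficients of polylogarithmic size were considered, for the primes, by Bienvenu \cite{Bie}.

\begin{cor}\label{cor-forms}
Let $L_0,\dots,L_k$ be pairwise non-proportional linear forms in two variables, with integer coefficients of absolute value at most $N^{1-\theta}$. Then
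\[
\sum_{1\le m,n\le N}\bm\lambda\bigl(L_0(m,n)L_1(m,n)\cdots L_k(m,n)\bigr)=o(N^2).
\]
\end{cor}

The exponent $1$ is a natural boundary here, since a primitive form with coefficients of size $N$ takes each value only $O(1)$ times.

The third is M\"obius disjointness, with ordinary averages, from a very large class of sequences.

\begin{cor}\label{cor-periodic}
Let $\xi_1,\dots,\xi_k$ be periodic sequences bounded by $1$, each with a period at most $X^{1-\theta}$. Let $P$ be a real polynomial of degree at most $k$. Then
\[
\sum_{n\le X}\bm\mu(n)\,\xi_1(n)\cdots\xi_k(n)\,e^{2\pi iP(n)}=o(X).
\]
\end{cor}

The product of the periods may far exceed $X$. The exponent $1$ is optimal, because a sequence of period $\lceil X\rceil$ can agree with $\bm\mu$ on $[1,X]$.

These results do not settle the logarithmic Sarnak conjecture. That would require the case $h=(1,\dots,1)$ with much smaller $H$, which our method does not reach. The constant $C$ is obtained by compactness.

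The proof of Theorem \ref{thm-A} uses neither nilsequences nor the inverse theorem for the Gowers norms. It has three steps. First, we show that box norms are unchanged by restriction to residue classes modulo most primes. This is a higher-order relative of Elliott's inequality \cite{Ell}, in the spirit of the Bessel inequalities of Tao and Ziegler \cite{TZ}. Its proof replaces a function by a dual function, as in Peluse and Prendiville \cite{PP}. Second, we deduce that averaging over prime dilations acts as a normal operator on structured functions. This moves the structure from scale $X$ to an arbitrarily large power of $X$. The idea of moving to larger scales comes from \cite{MRT2,Wal}, where individual frequencies are lifted. Third, at the large scale all directions can be made equal, and a Cauchy--Schwarz argument in the style of Gowers \cite{Gow} removes them one at a time.

Section \ref{sec-pre} collects basic tools, and Section \ref{sec-res} proves the restriction result. Theorem \ref{thm-A} is proved in Section \ref{sec-proof}. Section \ref{sec-app} contains the proofs of Theorem \ref{thm-B} and the corollaries.

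\section{Preliminaries}\label{sec-pre}

We write $e(t)=e^{2\pi it}$, $\E$ for an average, and $\cj$ for complex conjugation. The coordinatewise product of vectors is $a\circ b$. The parameter $X$ tends to infinity along a sequence, and other objects may depend on $X$ unless they are called fixed. Implied constants may depend on fixed quantities but not on $X$.

\subsection{Cut norms and box norms}
Let $B=B_1\times\dots\times B_k$ be a product of finite sets. Denote by $\Cyl(B)$ the convex hull of the cylinder functions on $B$. It is closed under products and conjugation, and it is preserved by restriction to smaller products. For $F:B\to\mathbb C$ put
\[
\|F\|_{\cut}=\max_{u\in\Cyl(B)}|\E Fu|,\qquad
\|F\|_\square^{2^k}=\E_{a^0,a^1\in B}\prod_{\omega\in\{0,1\}^k}\cj^{|\omega|}F(a^\omega),
\]
where $a^\omega=(a_1^{\omega_1},\dots,a_k^{\omega_k})$. We add $B$ as a subscript when necessary. We have
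\begin{equation}\label{eq-cutbox}
\|F\|_{\cut}\le\|F\|_\square,\qquad\text{and}\qquad \|F\|_\square^{2^k}\le\|F\|_{\cut}\ \text{ if }|F|\le1.
\end{equation}
The first inequality follows from $k$ applications of Cauchy--Schwarz. The second follows by fixing $a^1$.

For a function $F$ on $\Z$ write $F_{y,h}(a)=F(y+a\cdot h)$.

\begin{lem}\label{lem-shrink}
Let $F$ be bounded, $B=\prod[W_i]$ and $B'=\prod[W'_i]$. Let $m_i$ be non-zero integers with $|m_i|W_i'=o(W_i)$. Then
\[
\|F_{y,h}\|_{\cut,B}\le\E_{a\in B}\|F_{y+a\cdot h,\,m\circ h}\|_{\cut,B'}+o(1).
\]
\end{lem}
\begin{proof}
Extend an extremal cylinder function $u$ to $\Z^k$. Replace $a$ by $a+m\circ b$ and average over $b\in B'$; this costs $o(1)$. For each $a$, the function $b\mapsto u(a+m\circ b)$ is a cylinder function.
\end{proof}

\subsection{Dual functions}
Let $k\ge2$. Then every function of a single coordinate that is bounded by $1$ is a cylinder function. By Fourier inversion, if $\eta$ is smooth and compactly supported, then
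\begin{equation}\label{eq-smooth}
a\mapsto\eta\bigl((y+a\cdot h)/Y\bigr)\quad\text{lies in}\quad\|\widehat\eta\|_{1}\Cyl(B)
\end{equation}
for all $y,h,Y$ and every box $B\subset\Z^k$.

\begin{lem}\label{lem-dual}
Let $k\ge2$, $|F|\le1$, $h\in\N^k$ and $W\max h_i=o(Y)$. There is a function $\psi$ with $|\psi|\le1$, supported in $[Y/2,4Y]$, such that $\psi_{y,h}\in O_k(1)\Cyl([W]^k)$ for every $y\in\Z$, and
\[
\operatorname{Re}\sum_n\frac{F(n)\psi(n)}n\ge\sum_{Y\le y<2Y}\frac1y\|F_{y,h}\|_{\square,[W]^k}^{2^k}-o(1).
\]
\end{lem}
\begin{proof}
Fix a smooth $\eta:\mathbb R\to[0,1]$ that equals $1$ on $[1,2]$ and is supported in $[1/2,4]$. Put
\[
\psi(n)=\eta(n/Y)\,\E_{a,a'\in[W]^k}\prod_{\omega\ne0}\cj^{|\omega|}F\bigl(n+(\omega\circ(a'-a))\cdot h\bigr).
\]
The substitution $n=y+a\cdot h$ gives the inequality. Let $\pi\le1/W$ be the distribution of $a_i'-a_i$. At $n=y+b\cdot h$ with $b\in[W]^k$, the average in the definition of $\psi$ equals
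\[
\sum_{b'\in(-W,2W)^k}\ \prod_i\pi(b_i'-b_i)\prod_{\omega\ne0}\cj^{|\omega|}F(y+b^\omega\cdot h),\qquad b^0=b,\ b^1=b'.
\]
Each summand is $W^{-k}$ times a cylinder function of $b$. Now use \eqref{eq-smooth}.
\end{proof}

\subsection{A sieve majorant}
Fix $0<\varepsilon_0<1/2$. For positive integers $D,Q$ put
\begin{equation}\label{eq-varpi}
\varpi=\prod_{p<X^{\varepsilon_0},\ p\nmid Q}\Bigl(1-\frac1p\Bigr),\qquad\text{so that}\qquad
\frac1\varpi\asymp\log X\prod_{p<X^{\varepsilon_0},\ p\mid Q}\Bigl(1-\frac1p\Bigr).
\end{equation}
Let $\nu(j)=1/\varpi$ if $D+Qj$ has no prime factor $p<X^{\varepsilon_0}$ with $p\nmid Q$, and let $\nu(j)=0$ otherwise.

\begin{lem}\label{lem-sieve}
For fixed $R\ge0$ and $J,J'\ge X^{1/3}$, uniformly in $D$ and $Q$,
\[
\E_{j\in[J]}\,\E_{l^0,l^1\in[J']^R}\prod_{\gamma\in\{0,1\}^R}\nu\bigl(j+l_1^{\gamma_1}+\dots+l_R^{\gamma_R}\bigr)\ll1.
\]
In particular $\E_{j\in[J]}\nu(j)\ll1$.
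\end{lem}
\begin{proof}
The $2^R$ linear forms in $(j,l^0,l^1)$ are pairwise independent modulo every prime. So a prime $p\nmid Q$ excludes a proportion $2^R/p+O(p^{-2})$, always less than $1$, of the residue classes. The variables are equidistributed to all moduli up to a small power of $X$. An upper bound sieve \cite[Chapter 6]{FI} therefore shows that the proportion of surviving tuples is $O(\varpi^{2^R})$.
\end{proof}

\section{A restriction result}\label{sec-res}

In this section $\cP$ is a set of primes not exceeding $P$. It carries a probability measure all of whose atoms are $o(1)$. We write $\E_p$ or $\E_q$ for the corresponding average.

A \emph{pattern} consists of a finite set $V$, a colouring $c:V\to\{1,\dots,k\}$, and a family of subsets of $V$, called edges, on each of which $c$ is injective. Attach to each $v\in V$ a finite arithmetic progression $B_v\subset\Z$. Attach to each edge $e$ a function $F_e$ on $B_e=\prod_{v\in e}B_v$ with $|F_e|\le1$.

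Let $t$ be the mean of $\prod_eF_e(x_e)$ when the $x_v$ are independent and uniform on $B_v$. For $\rho\in(\Z/p\Z)^k$, let $t_{p,\rho}$ be the same mean conditioned on
\[
x_v\equiv\rho_{c(v)}\pmod p\qquad\text{for all }v\in V.
\]
If $p$ divides the common difference of some $B_v$, we put $t_{p,\rho}=t$.

\begin{prop}\label{prop-count}
Fix $j\ge0$ and a pattern whose edges have size at most $j$. Suppose that each common difference has $O(1)$ prime factors in $\cP$, and that $|B_v|/P^{2^{j+1}-1}\to\infty$ for each $v$. For each $p$ let $\rho$ be a random element of $(\Z/p\Z)^k$, any $j$ of whose coordinates are independent and uniform. Then
\[
\E_p\bigl|\E_\rho t_{p,\rho}-t\bigr|=o(1),
\]
uniformly in the functions $F_e$, the progressions and the laws of $\rho$.
\end{prop}

\begin{proof}
We use induction on $j$ and, for a given $j$, on the number of edges of size $j$. The case $j=0$ is trivial. A pattern with no edge of size $j$ is covered by the case $j-1$. So let $e$ be an edge of size $j\ge1$. We may discard the $O(1)$ primes that divide a common difference.

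Choose $\rho$, and then choose the $x_v$ in their classes modulo $p$. Let $\psi_p(x_e)$ be the conditional expectation of $\prod_{e'\ne e}F_{e'}$ given $x_e$. Let $\psi(x_e)$ be the corresponding conditional expectation without congruence conditions. Every edge $e'\ne e$ misses a vertex of $e$. Hence $\psi\in\Cyl(B_e)$, and the restriction of $\psi_p$ to each class modulo $p$ is an average of cylinder functions.

Since $|e|=j$, the law of $x_e$ is uniform on $B_e$ up to $o(1)$. So if $|u|\le1$, then $\E\,u(\psi_p-\psi)$ is, up to $o(1)$, the value of $\E_\rho t_{p,\rho}-t$ with $u$ in place of $F_e$. We can thus choose unimodular $\epsilon_p$ such that $F=\E_p\,\epsilon_p(\psi_p-\psi)$ satisfies
\[
\E_p\bigl|\E_\rho t_{p,\rho}-t\bigr|=\E\,F_eF+o(1).
\]
It suffices to prove that $\E|F|^2=o(1)$.

Take $u$ to be a cylinder function. This replaces $e$ by edges of size $j-1$, so the inner induction gives $\|F\|_{\cut}=o(1)$. Since $|F|\le2$, \eqref{eq-cutbox} gives $\|F\|_\square=o(1)$. Next expand one factor in $\E|F|^2$ and apply \eqref{eq-cutbox} on each class. We obtain
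\begin{equation}\label{eq-F2}
\E|F|^2\le\E_q\E_\kappa\bigl\|F|_\kappa\bigr\|_\square+\|F\|_\square+o(1),
\end{equation}
where $\kappa$ is a uniformly random class modulo $q$ in $B_e$.

We claim that
\begin{equation}\label{eq-same}
\E_q\E_\kappa\bigl\|F|_\kappa\bigr\|_\square^{2^j}=\|F\|_\square^{2^j}+o(1).
\end{equation}
On both sides, expand the factor at the vertex $\omega$ of the cube as an average over a prime $p_\omega$. Fix these $2^j$ primes, and let $d$ be their least common multiple. Condition on the classes $\sigma$ modulo $d$ of the $2j$ variables. If $q\nmid d$, then the probability of $\sigma$ given $\kappa$ is $1+o(1)$ times its unconditional probability. The primes $q\mid d$ have measure $o(1)$.

On $\sigma$, each of the $2^j$ factors is twice an average of cylinder functions, and this representation does not depend on $q$. We are left with a pattern whose edges have size at most $j-1$. Its progressions are shorter by a factor $O(P^{2^j})$, so the case $j-1$ applies. This proves \eqref{eq-same}. By H\"older's inequality, \eqref{eq-F2} now gives $\E|F|^2=o(1)$.
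\end{proof}

We shall use the following consequence. The classes in it are those on which a prime divides $y+a\cdot h$.

\begin{lem}\label{lem-key}
Let $k\ge2$ and $B=[W]^k$, with $W/P^{2^{k+1}}\to\infty$. Let $y\in\Z$, and let $h\in\Z^k$ have no coordinate divisible by a prime of $\cP$. Put
\[
\Lambda_p=\{a\in B:p\mid y+a\cdot h\},
\]
and suppose that each $a\in B$ lies in $O(1)$ of these sets. Let $\phi_p$ vanish off $\Lambda_p$, and let its restriction to each class $\kappa$ modulo $p$ lie in $O(1)\Cyl(\kappa)$. Let $S\in O(1)\Cyl(B)$. Put $V=\sum_p\phi_p-S$ and $V_q=V-\phi_q$. Then
\[
\E_q\E_{\kappa\subset\Lambda_q}\bigl\|V_q|_\kappa\bigr\|_\square^{2^k}=\|V\|_\square^{2^k}+o(1),
\]
where $\kappa$ runs over the $q^{k-1}$ classes modulo $q$ contained in $\Lambda_q$.
\end{lem}

\begin{proof}
Put $\phi_*=-S$ and $\Lambda_*=B$. Expand both box norms as sums over tuples $(p_\omega)\in(\cP\cup\{*\})^{2^k}$. On the left, the tuples containing $q$ are absent. For a given tuple, let $d$ be the least common multiple of its primes, and condition on the classes $\sigma$ modulo $d$ of the $2k$ variables.

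Only those $\sigma$ contribute for which $a^\omega\in\Lambda_{p_\omega}$ for all $\omega$. Their total probability, summed over all tuples, is
\[
\E_{a^0,a^1}\prod_\omega\bigl(1+\#\{p\in\cP:a^\omega\in\Lambda_p\}\bigr)=O(1).
\]
So it is enough to compare the two sides for each tuple and each $\sigma$, with an error that is $o(1)$ times the probability of $\sigma$.

The primes $q\mid d$ have measure $o(1)$. For the others, conditioning on $\kappa$ multiplies the probability of $\sigma$ by $1+o(1)$. On $\sigma$, every factor is $O(1)$ times an average of cylinder functions. Finally, $\kappa$ is uniform on the hyperplane $y+\kappa\cdot h\equiv0\pmod q$, so any $k-1$ of its coordinates are independent and uniform. Proposition \ref{prop-count} with $j=k-1$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm-A}}\label{sec-proof}

Fix $k,\theta,\delta$, and suppose that no constant $C$ works. We then have a sequence of counterexamples in which $C$, and hence $X$, tends to infinity. We shall prove \eqref{eq-concl} with a fixed constant along a subsequence, which is a contradiction.

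\subsection{The dilation operators}
Put $H'=\lfloor X^{\theta/2}\rfloor$. By Lemma \ref{lem-shrink} and the pigeonhole principle, there is $X'\asymp X$ such that
\[
\sum_{X'\le y<2X'}\frac1y\|f_{y,h}\|_{\cut,[H']^k}\gg1.
\]
Lemma \ref{lem-dual} gives a function $\psi_0$, supported in $[X'/2,4X']$, with
\begin{equation}\label{eq-start}
\Bigl|\sum_n\frac{f(n)\psi_0(n)}n\Bigr|\ge c_0=c_0(k,\delta)>0.
\end{equation}
Put $Z=4X'/H'\asymp X^{1-\theta/2}$, and note that $h_i=o(Z)$. For $y\ge1$ define
\[
B_y=\{a\in\Z^k:0\le a_i<y/Z\}.
\]
We write $F_y$ for the restriction of $F_{y,h}$ to $B_y$. On this box we have $y+a\cdot h=(1+o(1))y$.

Let $\varepsilon_1=2^{-k-5}\theta$, and let $\varepsilon_0<\varepsilon_1$ be fixed and small. Let $\cP$ consist of the primes in $[X^{\varepsilon_0},X^{\varepsilon_1}]$ that do not divide $h_1\cdots h_k$. Only $O(1)$ primes are removed, so
\[
\ell=\sum_{p\in\cP}\frac1p=\log(\varepsilon_1/\varepsilon_0)+o(1).
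\]
Give $p\in\cP$ the mass $1/(p\ell)$. Define
\[
\A F(n)=\E_p\,\overline{f(p)}F(pn),\qquad
\A^*F(n)=\frac1\ell\sum_{p\in\cP,\ p\mid n}f(p)F(n/p).
\]
These operators are adjoint with respect to the weight $1/n$. An integer $n\le X^{O(1)}$ has $O(1)$ prime factors in $\cP$, so both preserve boundedness on such a range.

Put $Y_0=X^{1-\theta/4}$ and $g=f1_{[Y_0,X]}$. Let $\tau(n)$ be the number of primes of $\cP$ dividing $n$. If $n\asymp X$ is not divisible by the square of such a prime, then
\[
\A^{*2}g(n)=f(n)\,\tau(n)(\tau(n)-1)/\ell^2.
\]
By the Tur\'an--Kubilius inequality, $|\tau(\tau-1)/\ell^2-1|$ has mean $O(\ell^{-1/2})$ on $[X'/2,4X']$, with an absolute constant. We now fix $\varepsilon_0$ so small that \eqref{eq-start} gives
\begin{equation}\label{eq-start2}
\Bigl|\sum_n\frac{\A^{*2}g(n)\psi_0(n)}n\Bigr|\ge c_0/2.
\end{equation}

\subsection{Lifting to a large scale}
The aim of this subsection is the following result.

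\begin{prop}\label{prop-lift}
Fix $r\ge1$. Along a subsequence, there is $Y$ with $X^{r\varepsilon_0}\le Y\le X^{r+2}$ such that
\[
\sum_{Y\le y<2Y}\frac1y\|(\A^{*r}g)_y\|_{\cut}\gg1.
\]
\end{prop}

Put $K=r+5$. Fix a non-principal ultrafilter on our sequence of $X$, and write $\lim$ for the limit along it. Let $\mathcal B$ be the space of sequences, indexed by $X$, of uniformly bounded functions supported in $[1,X^K]$. Put
\[
\langle F,G\rangle=\lim\frac1{\log X}\sum_n\frac{F(n)\overline{G(n)}}n.
\]
Let $\mathcal E$ be the Hilbert space obtained by dividing out null vectors and completing. We truncate $\A^*F$ at $X^K$. By Cauchy--Schwarz, $\A$ and $\A^*$ extend to bounded, mutually adjoint operators on $\mathcal E$.

Let $\cS$ consist of those $\phi\in\mathcal B$ for which there is a constant $C_\phi$ with $\phi_y\in C_\phi\Cyl(B_y)$ for all $X$ and all $y\ge1$. Let $\mathcal H$ be the closure of $\cS$ in $\mathcal E$, and let $\Pi$ be the orthogonal projection onto $\mathcal H$.

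The space $\cS$ is an algebra closed under conjugation. Hence $\Pi$ commutes with multiplication by real elements of $\cS$. Since $pB_y\subset B_{py}$, we have $\A\cS\subset\cS$, and therefore
\begin{equation}\label{eq-proj}
\Pi\A^*=\Pi\A^*\Pi.
\end{equation}
By \eqref{eq-smooth}, $\cS$ contains cutoffs: for $1\le Y_1\le Y_2\le X^K/2$ there is $\zeta\in\cS$, with $0\le\zeta\le1$, that equals $1$ on $[Y_1,Y_2]$ and is supported in $[Y_1/2,2Y_2]$.

Call $F\in\mathcal B$ \emph{admissible} if it is supported in $[X^{1-\theta/3},X^{K-1}]$. For such $F$ the relevant boxes have sides tending to infinity, so
\begin{equation}\label{eq-avg}
\sum_n\frac{F(n)}n=\sum_y\frac1y\,\E_{a\in B_y}F_y(a)+o(\log X).
\end{equation}
Put
\[
\mathcal U(F)=\lim\frac1{\log X}\sum_y\frac1y\|F_y\|_\square.
\]

\begin{lem}\label{lem-H}
Let $F\in\mathcal B$ be admissible, with $|F|\le M$.
\begin{enumerate}
\item If $\mathcal U(F)=0$, then $\Pi F=0$.
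\item We have $\mathcal U(F)^{4^k}\ll_M\|\Pi F\|$.
\item If $F$ is supported in $[Y_0/2,X^{K-2}]$, then $\Pi F$ is a limit of admissible elements of $\cS$ bounded by $M+1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $\phi\in\cS$, \eqref{eq-avg} and \eqref{eq-cutbox} give $|\langle F,\phi\rangle|\le C_\phi\,\mathcal U(F)$.

(2) We may assume that $M=1$. For each power of two $Y$ in $[X^{1-\theta/3}/4,X^{K-1}]$, let $\psi_Y$ be given by Lemma \ref{lem-dual} with $W=\lceil4Y/Z\rceil$. Each box meets the supports of $O(1)$ of the $\psi_Y$. So $\phi=\sum_Y\overline{\psi_Y}$ lies in $\cS$, and $\|\phi\|\ll1$. For $Y\le y<2Y$, the indicator of $B_y$ is a cylinder function on $[W]^k$ with mean $\gg1$. Hence
\[
\|F_y\|_\square^{2^k}\le\|F_y\|_{\cut}\ll\|F_{y,h}\|_{\square,[W]^k}.
\]
Lemma \ref{lem-dual} and H\"older's inequality give $\mathcal U(F)^{4^k}\ll|\langle F,\phi\rangle|\ll\|\Pi F\|$.

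(3) Let $S_0\in\cS$ be close to $\Pi F$. Let $S_1$ be $S_0$ composed with the radial retraction onto the disc of radius $M$. Then $|F-S_1|\le|F-S_0|$ pointwise. By the Weierstrass theorem, $S_1$ is a uniform limit of polynomials in $S_0,\overline{S_0}$ without constant term, so $S_1\in\mathcal H$. Pythagoras' theorem gives $\|\Pi F-S_1\|\le\|\Pi F-S_0\|$. Take a polynomial approximation to $S_1$, and multiply it by an admissible cutoff that equals $1$ on the support of $F$.
\end{proof}

Let $\zeta\in\cS$ be a cutoff for the interval $[Y_0,X^{K-3}]$. The next lemma is the normality mentioned in the introduction.

\begin{lem}\label{lem-normal}
If $\phi\in\mathcal H$ and $\zeta\phi=\phi$, then $\|\A\phi\|=\|\Pi\A^*\phi\|$.
\end{lem}

\begin{proof}
By continuity we may assume that $\phi\in\cS$ and that $\phi$ is supported in $[Y_0/2,2X^{K-3}]$. Put $G=\A^*\phi$, and let $S$ approximate $\Pi G$ as in Lemma \ref{lem-H}(3). Put $V=G-S$. For $q\in\cP$ define
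\[
G_q(n)=G(n)-\ell^{-1}f(q)1_{q\mid n}\phi(n/q),\qquad V_q=G_q-S.
\]
Then
\[
G_q(qn)=\frac1\ell\sum_{p\in\cP,\ p\mid n,\ p\ne q}f(p)\phi(qn/p).
\]
It follows that $\E_q\overline{f(q)}G_q(qn)=\A^*\A\phi(n)+o(1)$, uniformly in $n$. Therefore
\begin{equation}\label{eq-diff}
\|\A\phi\|^2-\langle\A S,\phi\rangle=\lim\E_q\frac{\overline{f(q)}}{\log X}\sum_n\frac{V_q(qn)\overline{\phi(n)}}n.
\end{equation}
By \eqref{eq-avg} and \eqref{eq-cutbox}, the inner sum is
\begin{equation}\label{eq-inner}
\ll_\phi\sum_{Y_0/4\le y\le2X^{K-3}}\frac1y\bigl\|b\mapsto V_q(qy+qb\cdot h)\bigr\|_{\square,B_y}+o(\log X).
\end{equation}

We rewrite this in terms of classes modulo $q$. For each $y$ and each $a^*\in[q]^k$ put $y'=qy-a^*\cdot h=(1+o(1))qy$. The class $\kappa$ of $a^*$ in $B_{y'}$ lies in $\Lambda_q(y')=\{a\in B_{y'}:q\mid y'+a\cdot h\}$. It is a box with sides $(1+o(1))y/Z$, and on it $(V_q)_{y'}$ is the function in \eqref{eq-inner}. Each $y$ gives $q^k$ pairs $(y',\kappa)$, distinct $y$ give distinct pairs, and each $y'$ has $q^{k-1}$ such classes. So \eqref{eq-inner} is
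\[
\ll\sum_{Y_0/4\le y'\le X^{K-1}}\frac1{y'}\,\E_{\kappa\subset\Lambda_q(y')}\bigl\|(V_q)_{y'}|_\kappa\bigr\|_\square+o(\log X).
\]

We apply Lemma \ref{lem-key} to $B_{y'}$, with $P=X^{\varepsilon_1}$ and
\[
\phi_p(a)=\ell^{-1}f(p)\,\phi\bigl((y'+a\cdot h)/p\bigr)\qquad\text{on }\Lambda_p(y').
\]
The side of $B_{y'}$ is at least $X^{\theta/5}$, while $P^{2^{k+1}}=X^{\theta/16}$. On the class $a=a^*+pb$, the function $\phi_p$ is a constant times a restriction of $\phi_{y''}$, where $y''=(y'+a^*\cdot h)/p\ge y'/p$. So the hypotheses hold.

By H\"older's inequality, \eqref{eq-diff} is therefore $O(\mathcal U(V)^{1/2^k})$. The implied constant does not depend on $S$, because the approximants $S$ are uniformly bounded. Now let $S\to\Pi G$. Then $\Pi V\to0$, so $\mathcal U(V)\to0$ by Lemma \ref{lem-H}(2). Also $\langle\A S,\phi\rangle=\langle S,G\rangle\to\|\Pi G\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-lift}]
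Put $g_j=\Pi\A^{*j}g$ for $0\le j\le r$. Then $\zeta g_j=g_j$, and $g_{j+1}=\Pi\A^*g_j$ by \eqref{eq-proj}.

We first show that $g_1\ne0$. Put $\Phi=(\log X)\,\A\overline{\psi_0}$. On a given box $B_y$, only primes $p\asymp X/y$ contribute to $\Phi$, and the primes of $\cP$ in such a range have mass $O(1/\log X)$. Also $pB_y\subset[H']^k$ whenever $py\le4X'$. Hence $\Phi\in\cS$. By \eqref{eq-start2}, $|\langle\A^*g,\Phi\rangle|\ge c_0/2$, so $g_1\ne0$.

Suppose that $g_{j+1}=0$ for some $1\le j<r$. Lemma \ref{lem-normal} gives $\A g_j=0$, and then
\[
\|g_j\|^2=\langle g_j,\A^*g_{j-1}\rangle=\langle\A g_j,g_{j-1}\rangle=0.
\]
Since $g_1\ne0$, we conclude that $g_r\ne0$. By Lemma \ref{lem-H}(1), $\mathcal U(\A^{*r}g)>0$. The function $\A^{*r}g$ is supported in $[Y_0X^{r\varepsilon_0},X^{1+r\varepsilon_1}]$. The proposition follows from the pigeonhole principle and \eqref{eq-cutbox}.
\end{proof}

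\subsection{Lowering the order}
The ultrafilter is no longer needed. From now on all parameters are $X^{O(1)}$, and all directions are equal.

\begin{de}
Let $T\ge X$ and $Y\ge T^3$, and put $W=\lfloor Y/T^2\rfloor$. A bounded function $F$ is \emph{$(j,T)$-structured at scale $Y$} if there is a positive integer $Q\le T$ such that
\[
\sum_{Y\le y<2Y}\frac1y\bigl\|a\mapsto F\bigl(y+Q(a_1+\dots+a_j)\bigr)\bigr\|_{\cut,[W]^j}\gg1.
\]
\end{de}

For fixed $s\ge0$ we have
\begin{equation}\label{eq-alpha}
\A^{*s}G(n)=\sum_{d\mid n}\alpha_s(d)G(n/d),\qquad \alpha_s(d)\ll1,\qquad\sum_d\frac{|\alpha_s(d)|}d\le1.
\end{equation}
Here $\alpha_s$ is supported on products of $s$ primes from $\cP$. In the next two lemmas we assume that
\begin{equation}\label{eq-par}
X^{s\varepsilon_0}\ge T^5,\qquad T'=X^{c_ks\varepsilon_1},\qquad Y\ge T'^4,\qquad\text{where } c_k=2^{2^{k-2}}+3.
\end{equation}

\begin{lem}\label{lem-lower}
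Let $2\le m\le k$ and let $G$ be bounded. If $\A^{*s}G$ is $(m,T)$-structured at scale $Y$, then $G$ is $(m-1,T')$-structured at some scale in $[Y/T',Y]$.
\end{lem}

\begin{proof}
We may assume that $|G|\le1$. Put $R=2^{m-2}$, $J=\lfloor X\rfloor$ and $J'=\lfloor X^{1/2}\rfloor$.

\emph{Step 1: a short progression of dilations.}
Take $\psi$ from Lemma \ref{lem-dual}, applied to a constant multiple of $\A^{*s}G$ with $m$ directions equal to $Q$. By \eqref{eq-alpha},
\[
\sum_d\frac{|\alpha_s(d)|}d\,\Bigl|\sum_x\frac{G(x)\psi(dx)}x\Bigr|\gg1.
\]
Cover $[X^{s\varepsilon_0},X^{s\varepsilon_1}]$ by blocks of $QJ$ consecutive integers. Split each block into $Q$ progressions $d_j=D+Qj$, $j\in[J]$. A progression contributes only if $(D,Q)$ has no prime factor below $X^{\varepsilon_0}$. By \eqref{eq-varpi}, the sum of $J/D$ over such progressions is $O(1/\varpi)$. Also $|\alpha_s(d_j)|\ll\varpi\nu(j)$. So for one progression, with $T^5\le D\ll X^{s\varepsilon_1}$,
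\begin{equation}\label{eq-prog}
\E_{j\in[J]}\,\nu(j)\Bigl|\sum_x\frac{G(x)\psi(d_jx)}x\Bigr|\gg1.
\end{equation}
Only integers $x$ in $I=[Y/4D,4Y/D]$ occur. Put
\[
N=\Bigl\lfloor\frac WX\Bigr\rfloor,\quad M_1=\Bigl\lfloor\frac N{DX}\Bigr\rfloor,\quad M=\Bigl\lfloor\frac{M_1}X\Bigr\rfloor,\quad M'=\Bigl\lfloor\frac M{D^{2^R+1}}\Bigr\rfloor.
\]
All of these tend to infinity, by \eqref{eq-par}. Write $\Sigma b$ for the sum of the coordinates of $b$. Replace $x$ by $x+Q\Sigma b$ in \eqref{eq-prog}, where $b\in[M_1]\times[M]^{m-1}$. We obtain $\E_{x\in I}\eta_x\gg1$, where
\[
\eta_x=\E_j\nu(j)\bigl|\E_b\,G_x(\Sigma b)\,\psi\bigl(Dx+Q(jx+d_j\Sigma b)\bigr)\bigr|
\]
and $G_x(n)=G(x+Qn)1_{[M_1]}(n)$.

\emph{Step 2: passing to a single cylinder factor.}
Fix $x$, and put $y=Dx-QmN$. For $z=(z_2,\dots,z_m)\in[N]^{m-1}$ put
\[
a_1=mN+jx+d_jb_1-\Sigma z,\qquad a_i=z_i+d_jb_i\quad(2\le i\le m).
\]
Then $a\in[W]^m$, and the argument of $\psi$ in $\eta_x$ is $y+Q\Sigma a$. The function $a\mapsto\psi(y+Q\Sigma a)$ lies in $O(1)\Cyl([W]^m)$. So there is one cylinder function $u_1\cdots u_m$, depending on $x$, such that
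\[
\eta_x\ll\E_j\nu(j)\,\E_z\Bigl|\E_b\,G_x(\Sigma b)\prod_iu_i(a)\Bigr|.
\]
For $i\ge2$, the factor $u_i(a)$ does not depend on $b_i$. The factor $u_1$ is a function $u$ of $(a_2,\dots,a_m)$, which we extend by zero.

Apply \eqref{eq-cutbox} in the variables $b_2,\dots,b_m$, followed by H\"older's inequality and Lemma \ref{lem-sieve}. We use the notation
\[
\Delta_vG_x(n)=\prod_\omega\cj^{|\omega|}G_x(n+\omega\cdot v),\qquad\Delta_vu(z)=\prod_\omega\cj^{|\omega|}u(z+\omega\circ v).
\]
Since $M=o(M_1)$ and $DM=o(N)$, the result is
\begin{equation}\label{eq-CS}
\eta_x^{2^{m-1}}\ll\Bigl|\E_v\Bigl(\frac1{M_1}\sum_n\Delta_vG_x(n)\Bigr)\E_j\nu(j)\,\E_z\Delta_{d_jv}u(z)\Bigr|+o(1).
\end{equation}
Here $v=(v_2,\dots,v_m)$ is the difference of two independent uniform elements of $[M]^{m-1}$.

Write $v=(v_2,v')$ and $z=(z_2,z')$. Define a measure on $\mathbb R/\Z$, of mass at most $1$, by
\[
d\sigma_{x,v'}(\beta)=\frac1{M_1}\Bigl|\sum_n\Delta_{v'}G_x(n)e(n\beta)\Bigr|^2d\beta.
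\]
The first bracket in \eqref{eq-CS} equals $\int e(v_2\beta)\,d\sigma_{x,v'}(\beta)$. For given $v'$ and $\beta$ put
\[
U_j(z)=\prod_{\omega\in\{0,1\}^{m-2}}\cj^{|\omega|}u(z_2,z'+d_j\,\omega\circ v'),\qquad
\xi_j(z)=\E_{v_2}e(v_2\beta)\overline{U_j(z_2+d_jv_2,z')}.
\]
Then \eqref{eq-CS} becomes
\begin{equation}\label{eq-Theta}
\eta_x^{2^{m-1}}\ll\E_{v'}\int|\Theta|\,d\sigma_{x,v'}+o(1),\qquad\Theta=\E_j\nu(j)\,\E_zU_j(z)\xi_j(z).
\end{equation}
The law of $v_2$ is almost invariant under small shifts, so
\begin{equation}\label{eq-xi}
\xi_j(z_2+d_jn,z')=e(-n\beta)\,\xi_j(z)+O(|n|/M)\qquad(n\in\Z).
\end{equation}

\emph{Step 3: the frequency $\beta$ is nearly rational.}
The function $U_j$ has $R$ factors, indexed by $\omega$. For $l=(l_\omega)\in[J']^R$, make the substitution
\[
j\mapsto j+\sum_\omega l_\omega,\qquad z'\mapsto z'-Q\sum_\omega l_\omega\,\omega\circ v'.
\]
It changes $\Theta$ by $o(1)$, since $\nu\ll\log X$ and $QJ'M=o(N)$. After the substitution, the factor indexed by $\omega$ does not depend on $l_\omega$. Apply \eqref{eq-cutbox} in $l$ and H\"older's inequality in $(j,z)$. This gives
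\[
|\Theta|^{2^R}\le\E_{\bf j}\,\nu({\bf j})\Bigl|\E_z\prod_{\gamma\in\{0,1\}^R}\cj^{|\gamma|}\xi_{j_\gamma}(z_2,z'_\gamma)\Bigr|+o(1).
\]
Here ${\bf j}$ is the random cube with vertices $j_\gamma=j+\sum_\omega l_\omega^{\gamma_\omega}$, and $\nu({\bf j})=\prod_\gamma\nu(j_\gamma)$. The $z'_\gamma$ are translates of $z'$ that do not depend on $z_2$. By Lemma \ref{lem-sieve}, $\E_{\bf j}\nu({\bf j})\ll1$.

Define the integers
\[
D_{\bf j}=\prod_\gamma d_{j_\gamma},\qquad Q_{\bf j}=D_{\bf j}\sum_\gamma\frac{(-1)^{|\gamma|}}{d_{j_\gamma}}.
\]
Replace $z_2$ by $z_2+D_{\bf j}n$, and average over $n\in[M']$. Since $D_{\bf j}M'=o(M)$, \eqref{eq-xi} yields
\begin{equation}\label{eq-major}
|\Theta|^{2^R}\le\E_{\bf j}\,\nu({\bf j})\,\bigl|\E_{n\in[M']}e(nQ_{\bf j}\beta)\bigr|+o(1).
\end{equation}
All the error terms are uniform in $x$, $v'$ and $\beta$.

\emph{Step 4: conclusion.}
Combine \eqref{eq-Theta} and \eqref{eq-major}, and use H\"older's inequality. We get
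\[
\E_{\bf j}\,\nu({\bf j})\,\E_{x\in I}\E_{v'}\int\bigl|\E_{n\in[M']}e(nQ_{\bf j}\beta)\bigr|^2d\sigma_{x,v'}(\beta)\gg1.
\]
The cubes with $l^0_\omega=l^1_\omega$ for some $\omega$ contribute $O((\log X)^{2^R}/J')=o(1)$. For every other cube, $Q_{\bf j}/D_{\bf j}$ is an $R$-fold difference of the function $1/d$ with non-zero steps. The $R$-th derivative of this function has constant sign for $d>0$, so $Q_{\bf j}\ne0$.

We may therefore fix one cube with $0<|Q_{\bf j}|\ll D^{2^R-1}$ for which the inner average is $\gg1$. By Parseval's identity,
\[
\E_{x\in I}\E_{v'}\frac1{M_1}\sum_n\bigl|\E_{n'\in[M']}\Delta_{v'}G_x(n+Q_{\bf j}n')\bigr|^2\gg1.
\]
We have $|Q_{\bf j}|M'+M=o(M_1)$ and $QM_1=o(|I|)$. So the left side equals
\[
\E_{x\in I}\|G_{x,h'}\|_{\square,\,[M']\times[M]^{m-2}}^{2^{m-1}}+o(1),\qquad h'=(QQ_{\bf j},Q,\dots,Q).
\]
By \eqref{eq-cutbox}, the corresponding cut norms have average $\gg1$. Apply Lemma \ref{lem-shrink} to make all $m-1$ directions equal to $Q|Q_{\bf j}|\le T'$, and choose a dyadic scale $Y'\asymp Y/D$. The new side $\lfloor Y'/T'^2\rfloor$ is $o(M')$ and $o(M/|Q_{\bf j}|)$, as that lemma requires.
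\end{proof}

\subsection{Structure of order one}

\begin{lem}\label{lem-one}
Fix $s'\ge0$ and assume \eqref{eq-par}. Suppose that $F=\A^{*(s+s')}g$ is $(1,T)$-structured at scale $Y$. Then \eqref{eq-concl} holds with a fixed constant, with $q\le T$ and $|t|\le T^8$.
\end{lem}

\begin{proof}
There is a function $\beta$, with $|\beta|\le1$ and support in $[Y,2Y)$, such that $\psi(n)=\E_{a\in[W]}\beta(n-Qa)$ satisfies
\[
\Bigl|\sum_n\frac{F(n)\psi(n)}n\Bigr|\gg1.
\]
Note that $|\psi(n+Qb)-\psi(n)|\le2|b|/W$.

Write $n=wm$, where $(m,Q)=1$ and every prime factor of $w$ divides $Q$. We have
\[
\sum_{n\le3Y}\log w\le3Y\sum_{p\mid Q}\frac{\log p}{p-1}\ll Y\log\log X,
\]
and only $O(1)$ primes of $\cP$ divide $Q$. So we may discard all $n$ for which $w>X^{1/10}$ or $w$ has a prime factor in $\cP$. The sum of $1/w$ over all possible $w$ is $Q/\varphi(Q)$. Hence for one remaining $w$,
\[
\Bigl|\sum_{(m,Q)=1}\frac{F(wm)\psi(wm)}m\Bigr|\gg\frac{\varphi(Q)}Q.
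\]
For $(m,Q)=1$, multiplicativity gives $F(wm)=f(w)\sum_{d\mid m}\alpha_s(d)G(m/d)$, where
\[
G(x)=\sum_{d'\mid x}\alpha_{s'}(d')f(x/d')\,1_{[Y_0,X]}(wx/d').
\]
We restrict $d$ to a range $[D,2D)$ with $T^5\le D\le T'$, losing a factor $O(\log X)$. Then $x=m/d$ lies in $[N/2,3N]$, where $N=Y/(wD)\ge Q$.

Consider the group $\Gamma=(\Z/Q\Z)^\times\times\mathbb R_{>0}$. Its Haar measure is the uniform probability measure times $dv/v$. Integers coprime to $Q$ embed diagonally in $\Gamma$. Summing over such integers, put
\[
\mu_1=\log X\sum_{D\le d<2D}\frac{\alpha_s(d)}d\,\delta_d,\qquad
\mu_2=\frac Q{\varphi(Q)}\sum_{N/2\le x\le3N}\frac{G(x)}x\,\delta_x.
\]
Let $\kappa$ be the uniform probability density on $\{1\}\times[1,\exp(T^{-3})]$. A value of $|\mu_1|*\kappa$ involves the $d$ in a progression modulo $Q$ with $O(D/QT^3)$ terms, and $D/QT^3\ge X$. So Lemma \ref{lem-sieve} and \eqref{eq-varpi} give
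\[
|\mu_1|*\kappa\ll\frac{\varphi(Q)}Q\,\varpi\log X\ll1.
\]
Thus $\|\mu_1*\kappa\|_2\ll1$, and both $\mu_1$ and $\mu_2$ have total variation $O(1)$.

Define $\Psi(c,v)=\psi(wm)$, where $m$ is the least integer with $m\ge v$ and $m\equiv c\pmod Q$. We have shown that $|\int\Psi\,d(\mu_1*\mu_2)|\gg1$. Translating an integer point of $\Gamma$ by an element of the support of $\kappa$ changes $\Psi$ by $O((w+Y/T^3)/W)=o(1)$. Also $\|\Psi\|_2\ll1$. Therefore $\|\mu_1*\mu_2*\kappa\|_2\gg1$, and Plancherel's theorem gives
\[
\sum_{\chi\bmod Q}\int_{\mathbb R}|\widehat{\mu_1}\widehat{\mu_2}\widehat\kappa|^2(\chi,t)\,dt\gg1.
\]
Since $|\widehat\kappa|\le2T^3/|t|$, the range $|t|>T^8$ contributes $O(1/T)$. Since $\|\mu_1*\kappa\|_2\ll1$, there are $\chi$ and $|t|\le T^8$ with $|\widehat{\mu_2}(\chi,t)|\gg1$.

Insert the definition of $G$ and use $\sum|\alpha_{s'}(d')|/d'\le1$. We find an interval $I\subset[Y_0X^{-1/10},X]$, whose endpoints have ratio at most $6$, such that
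\[
\Bigl|\sum_{n\in I}f(n)\chi(n)n^{-1-it}\Bigr|\gg\frac{\varphi(Q)}Q.
\]
Partial summation gives \eqref{eq-concl} with $q=Q$.
\end{proof}

\subsection{Completion of the proof}
Put $\tau_k=k$. For $j=k,\dots,1$, let $s_j$ be the least integer with $s_j\varepsilon_0\ge5\tau_j$, and put $\tau_{j-1}=c_ks_j\varepsilon_1$. Write $T_j=X^{\tau_j}$. Fix $r\ge s_1+\dots+s_k$ with $r\varepsilon_0\ge(k+4)\tau_0$.

Apply Proposition \ref{prop-lift}. Then use Lemma \ref{lem-shrink} to replace each direction $h_i$ by $Q=h_1\cdots h_k\le T_k$. This shows that $\A^{*r}g$ is $(k,T_k)$-structured at a scale $Y\gg T_0^{k+4}$.

Apply Lemma \ref{lem-lower} with $(m,s,T)=(j,s_j,T_j)$, for $j=k,\dots,2$. Each application lowers the scale by a factor at most $T_0$, so \eqref{eq-par} remains valid. We find that $\A^{*(r-s_k-\dots-s_2)}g$ is $(1,T_1)$-structured at a scale at least $T_0^4$.

Lemma \ref{lem-one} now gives \eqref{eq-concl} along a subsequence, with $q,|t|\le X^{8\tau_1}$ and a fixed constant. This is the desired contradiction, and Theorem \ref{thm-A} is proved. \qed

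\section{Applications}\label{sec-app}

\subsection{The M\"obius and Liouville functions}

\begin{proof}[Proof of Theorem \ref{thm-B}]
By \cite{OAI}, $L(s,\chi)\ne0$ for $\operatorname{Re}s>7/8$ and all Dirichlet characters $\chi$. Littlewood's argument (compare \cite[Chapter 13]{MV}) then gives
\[
1/L(\sigma+it,\chi)\ll_\varepsilon\bigl(q(2+|t|)\bigr)^\varepsilon\qquad(\sigma\ge9/10)
\]
for every $\varepsilon>0$ and every $\chi$ modulo $q$. By Perron's formula,
\[
\sum_{n\le M}\bm\mu(n)\chi(n)n^{-it}\ll_\varepsilon M^{15/16}\bigl(q(2+|t|)\bigr)^\varepsilon.
\]
The same bound holds for $\bm\lambda$, since $\bm\lambda(n)=\sum_{d^2\mid n}\bm\mu(n/d^2)$. Given $C$, choose $\varepsilon$ small in terms of $C$. Then \eqref{eq-concl} fails for large $X$, and Theorem \ref{thm-A} applies with any $\delta>0$.
\end{proof}

We shall use Theorem \ref{thm-B} in the following form. Let $f\in\{\bm\mu,\bm\lambda\}$, let $H\ge X^\theta$, and let $h_1,\dots,h_k$ be non-zero integers with $H\max|h_i|=o(X)$. Then
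\begin{equation}\label{eq-signed}
\sum_{|y|\le X}\|f_{y,h}\|_{\cut,[H]^k}=o(X).
\end{equation}
Indeed, all but $o(X)$ of the boxes lie in $[1,X]$ or in $[-X,-1]$. The function $f$ is even, and the reflection $a_i\mapsto H-1-a_i$ changes the sign of $h_i$.

\subsection{Dilates, binary forms and periodic sequences}

\begin{proof}[Proof of Corollary \ref{cor-dilates}]
Replace the absolute value by a factor $b(d)$ with $|b(d)|\le1$. Put $H=\lfloor D^{1/2}\rfloor$. For $(a_0,\dots,a_k)\in[H]^{k+1}$, make the substitution
\[
d\mapsto d+\sum_{j=1}^ka_j,\qquad n\mapsto n+a_0-\sum_{j=1}^ka_jh_j,
\]
and average over $a$. This changes the sum by $o(DX)$. Now $b$ does not depend on $a_0$. For $i\ge1$, the factor $\bm\lambda(n+dh_i)$ does not depend on $a_i$. The remaining factor is $\bm\lambda_{n,h'}(a)$ with $h'=(1,-h_1,\dots,-h_k)$. Apply \eqref{eq-signed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-forms}]
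Since $\bm\lambda$ is completely multiplicative, we may assume that the forms are primitive. Let $B\le N^{1-\theta}$ be the largest absolute value of a coefficient, and assume that it occurs in $L_0$. Put $X=2BN$ and $H=\lfloor N^{\theta/2}\rfloor$, so that $H\ge X^{\theta/5}$ for large $N$.

For $1\le i\le k$, let $v_i$ be a primitive integer vector with $L_i(v_i)=0$. Let $v_0$ be a standard basis vector with $L_0(v_0)\ne0$. Then $h_i=L_0(v_i)$ satisfies $0<|h_i|\le2B^2$, so $H|h_i|=o(X)$.

Translate $(m,n)$ by $\sum a_iv_i$, and average over $a\in[H]^{k+1}$. Since $HB=o(N)$, this costs $o(N^2)$. For $i\ge1$, the factor $\bm\lambda(L_i)$ does not depend on $a_i$. The form $L_0$ takes values in $[-X,X]$, and it takes each value at most $2N/B$ times. So the sum is at most
\[
\frac{2N}B\sum_{|y|\le X}\|\bm\lambda_{y,h}\|_{\cut,[H]^{k+1}}+o(N^2)
\]
in absolute value. This is $o(N^2)$ by \eqref{eq-signed}.
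\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-periodic}]
Let $h_i\le X^{1-\theta}$ be a period of $\xi_i$. Put $h_{k+1}=1$ and $H=\lfloor X^{\theta/2}\rfloor$. Replace $n$ by $n+a\cdot h$, and average over $a\in[H]^{k+1}$. This costs $o(X)$.

The factor $\xi_i(n+a\cdot h)$ does not depend on $a_i$. Every monomial of $a\mapsto P(n+a\cdot h)$ omits one of the $k+1$ variables, so $e(P(n+a\cdot h))$ is a cylinder function of $a$. The result follows from \eqref{eq-signed}.
\end{proof}

\end{document}
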